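# A fully polynomial approximation scheme for optimal stopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an optimal stopping problem with $T$ dates and rewards in $[0,1]$, driven by an arbitrary process that can only be simulated. We show that its value can be estimated within $\varepsilon$, and an $\varepsilon$-optimal rule executed, at cost $T\cdot\mathrm{poly}(1/\varepsilon)$. The best previous bound polynomial in $T$ was $\exp(O(\varepsilon^{-2}))\,T^{O(1/\varepsilon)}$. More generally, any game against nature with at most $N$ action sequences can be solved within $\varepsilon$ at cost $\mathrm{poly}(N/\varepsilon)$, whatever its depth. The method repeatedly deletes decision dates at random, guided by the first-order sensitivity of the optimal value.

## 1. Introduction

A process is observed at dates $1,\dots,T$. The reward $Z_t$ is a known function of the history up to date $t$, and
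$$\mathrm{OPT}=\sup_\tau \mathbb E Z_\tau ,$$
where $\tau$ ranges over stopping times. A simulator extends any given history by one step, drawn from the correct conditional law. We assume nothing about dimension, smoothness or dependence on the past. Simulator calls, reward evaluations, arithmetic operations and coin tosses each have unit cost.

### Previous results

- Nested simulation [4, 8] has cost exponential in $T$.
- Multilevel methods [12, 15] improve the dependence on $\varepsilon$ but remain exponential in $T$. For nonsmooth problems such as stopping, Şen, Hu and Kuhn [12] use $O(\varepsilon^{-2}\log^{2T-2}(1/\varepsilon))$ scenarios for fixed $T$.
- For discounted problems, Beck, Jentzen, Kleinberg and Kruse [2] obtain cost $O(\varepsilon^{-c})$. Their exponent $c$ is unbounded as the discount factor tends to $1$.
- Chen and Goldberg [5] gave the first algorithm polynomial in $T$ for fixed $\varepsilon$. For bounded rewards it costs $\exp(O(\varepsilon^{-2}))\,T^{O(1/\varepsilon)}$.
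- With stronger oracles, AmaniHamedani, Aouad, Işık, Kesselheim and Saberi [1] obtain a $(1-\varepsilon)$-approximation for arbitrary nonnegative rewards. It takes time $\mathrm{poly}\big(I^{\log^* I+1/\varepsilon}(1/\varepsilon)^{1/\varepsilon^2}\big)$, where $I$ is the input size.

These results leave open whether the cost can be polynomial in $T$ and $1/\varepsilon$ simultaneously. We prove that it can.

### New results

In the following statements $0<\varepsilon\le 1/2$, and every $O(1)$ is an absolute constant.

**Theorem 1.** Suppose $Z_t\in[0,1]$. Each of the following can be done at worst-case cost $T\varepsilon^{-O(1)}$:

1. computing a number within $\varepsilon$ of $\mathrm{OPT}$ with probability at least $3/4$;
2. running, online, a randomized stopping rule with $\mathbb EZ_\tau\ge \mathrm{OPT}-\varepsilon$.

We deduce this from a more general theorem. A *game against nature* has a measurable space of positions. Each position $x$ has a known integer *size* $N(x)\ge1$. Given $x$, a simulator returns an independent sample from a law that depends on $x$. The sample is either

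- a final payoff $z\in[0,1]$, or
- a pair of positions $(x',x'')$ with $N(x')+N(x'')\le N(x)$, of which the player chooses one.

The value $V(x)$ is the expectation of $z$ or of $\max\{V(x'),V(x'')\}$, whichever applies. It is well defined by induction on size. The size counts only the player's action sequences; nature may have infinitely many moves. Optimal stopping is a game of size $T$ and depth $T$.

**Theorem 2.** At worst-case cost $(N(x)/\varepsilon)^{O(1)}$, one can estimate $V(x)$ within $\varepsilon$ with probability at least $3/4$. At the same cost, one can play from $x$ with expected payoff at least $V(x)-\varepsilon$.

One rewarded leaf hidden in a deterministic tree forces cost $\Omega(N)$, and a biased coin forces cost $\Omega(\varepsilon^{-2})$. So the complexity of estimating the value is $(N/\varepsilon)^{\Theta(1)}$.

**Corollary 3 (relative error).** Let $Z_t\ge0$ and $M=\max_tZ_t$. Suppose $\mathbb EM^2\le\gamma(\mathbb EM)^2<\infty$ for a known $\gamma$. Then Theorem 1 holds with error $\varepsilon\,\mathrm{OPT}$, at cost $T(\gamma/\varepsilon)^{O(1)}$.

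The bound in [5] under this assumption is $\exp(O(\gamma^8\varepsilon^{-6}))\,T^{O(\gamma^4\varepsilon^{-3})}$.

**Corollary 4 (the model of [1]).** Let the observations be the rewards themselves, taking $m$ known nonnegative values. Suppose oracles return, for each history, the probability of each next value and the conditional expectation of $\max_tZ_t$. Then a randomized rule earning at least $(1-\varepsilon)\mathrm{OPT}$ can be run at cost $m(T/\varepsilon)^{O(1)}$.

For explicitly given mixtures of product distributions, both oracles run in polynomial time [1]. So that problem has a fully polynomial scheme.

**Corollary 5 (interactive proofs).** Suppose a language has a public-coin interactive proof in which the prover sends $b=b(n)$ bits in total, over any number of rounds. Then the language is in $\mathrm{BPTIME}(2^{O(b)}\mathrm{poly}(n))$. For private coins, the same holds with an NP oracle.

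Goldreich and Håstad [7] proved both statements with $2^{O(b\log b)}$ in place of $2^{O(b)}$.

The exponent produced by our proof is astronomically large. The results establish polynomial complexity; they do not give a practical algorithm.

### The idea

Kern, Simroth and Zähle [9] propose to decide which simplifications of a Markov decision model are harmless by differentiating the optimal value along mixtures $(1-\lambda)P+\lambda P'$ of transition kernels. A quantity in our algorithm resembles this diagnostic.

At a given state, mix the kernel of "stop" with that of "continue". The derivative measures how much that opportunity to stop matters. We keep each date with probability proportional to an upper bound on this sensitivity, and delete the other dates.

Suppose values are already available to accuracy $R\varepsilon$, so that only near-optimal decisions remain unresolved. We show that the problem can then be shortened to $\mathrm{poly}(R)$ dates. We do this successively for $R=\dots,R_0^4,R_0^2,R_0$. Because these scales are doubly exponential, the overheads at all scales below $R$ multiply to only $\mathrm{poly}(R)$. An $\varepsilon$-accurate computation therefore needs only $\mathrm{poly}(R)$ computations of accuracy about $R\varepsilon$, and this recursion has a polynomial solution.

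We borrow ideas from sensitivity sampling [10], reward shaping and recentring [11, 13], multilevel simulation [2, 6] and heavy paths [14]. The proofs of Theorems 1 and 2 are self-contained.

## 2. Sampling dates by sensitivity

Write $\mathbb E_t$ and $\mathbb P_t$ for conditioning on the information at date $t$. Consider a stopping problem on dates $0,\dots,n$ that pays $\sum_{t<\tau}r_t+e_\tau$, where $r$ and $e$ are bounded and adapted. Define
$$W_n=e_n,\qquad Q_t=r_t+\mathbb E_tW_{t+1},\qquad W_t=\max\{e_t,Q_t\},\qquad a_t=W_t-Q_t .$$
Since $r_t=W_t-\mathbb E_tW_{t+1}-a_t$, every stopping time $\theta$ satisfies
$$\mathbb E\Big[\sum_{t<\theta}r_t+e_\theta\Big]=\mathbb EW_0-\mathbb E\sum_{t<\theta}a_t-\mathbb E[W_\theta-e_\theta].\tag{1}$$
In particular, the optimal value is $\mathbb EW_0$.

If "stop" at the current state is replaced by "continue" with probability $\lambda$, the value there becomes
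$$\max\{(1-\lambda)e_t+\lambda Q_t,\;Q_t\}=W_t-\lambda a_t.$$
Thus $a_t$ is the sensitivity described above.

**Lemma 6.** Keep date $t$ with an adapted probability $p_t$, using a fresh coin. Suppose that $p_n=1$ and that $a_t(1-p_t)\le\delta p_t$ for $t<n$. Let $\rho$ be the first kept date $t<n$ with $a_t>0$, or $n$ if there is none. Then
$$W_\rho=e_\rho\qquad\text{and}\qquad\mathbb E\sum_{t<\rho}a_t\le\delta.$$

*Proof.* The first claim is immediate. The event $\{t\le\rho\}$ is decided before the coin at date $t$ is tossed. Hence
$$\mathbb E\sum_{t<\rho}a_t=\sum_{t<n}\mathbb E\big[1_{\{t\le\rho\}}a_t(1-p_t)\big]\le\delta\sum_{t<n}\mathbb E\big[1_{\{t\le\rho,\ a_t>0\}}p_t\big]=\delta\,\mathbb P(\rho<n).\qquad\square$$

## 3. Surrogate problems

Fix a game and a position $x$, and put $N=N(x)$. For notational convenience, treat a number $z\in[0,1]$ as a position of size $0$ with $V(z)=z$.

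A *surrogate of length $n$ and width $y$* is a Markov chain $S_0,\dots,S_n$, possibly with random initial state. The state $S_t$ displays:

- the date $t$;
- a position $u_t$ of size at most $N$, and an *option* $o_t$, which is a position of size at most $N/2$;
- a label, *open* or *closed*;
- a real *baseline* $g_t$ and, for $t<n$, a real reward $r_t$.

For the analysis only, put
$$U_t=\max\{V(u_t),V(o_t)\},\qquad Y_t=U_t-g_t,\qquad e_t=\begin{cases}(V(o_t)-g_t)_+&\text{if $t$ is open},\\0&\text{if $t$ is closed}.\end{cases}$$
We require the following along every path.

- **(S1)** $U_0=V(x)$.
- **(S2)** $0\le Y_t\le y$. For $t<n$, also $r_t\ge-y$ and $r_t+\mathbb E_tY_{t+1}\le Y_t$.
- **(S3)** $\sum_{t\text{ open}}N(o_t)\le N$.

Define $W,Q,a$ from $r,e$ as in Section 2. They are functions of the current state. Since $0\le e_t\le Y_t$, condition (S2) and backward induction give
$$|r_t|\le y,\qquad 0\le W_t\le Y_t\le y,\qquad 0\le a_t\le2y.\tag{2}$$
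The *value* of the surrogate is $\mathbb E[g_0+W_0]$. Its *defect* is $V(x)$ minus its value. By (S1) and (2), the defect is nonnegative.

**The initial surrogate.** Set $u_0=x$ and $o_0=0$. If $u_t$ is a number, set $u_{t+1}=o_{t+1}=u_t$. Otherwise call the simulator at $u_t$.

- If it returns a payoff $z$, set $u_{t+1}=o_{t+1}=z$.
- If it returns a pair, let $u_{t+1}$ be a member of larger size and $o_{t+1}$ the other member.

Make every date open and set $g_t=r_t=0$.

For any $n\ge N$ and $y\ge1$, this is a surrogate of length $n$, width $y$ and defect zero. Indeed, (S2) follows from $\mathbb E_tU_{t+1}=V(u_t)$, and (S3) follows from $N(o_{t+1})\le N(u_t)-N(u_{t+1})$. Finally, $u_n=o_n$ is a number, so backward induction gives $W_t=U_t$.

**Estimates.** An *$\eta$-estimate* of a number $q$ is a random number that always lies in $[q-\eta,q]$. We use estimates of two kinds of quantities:

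- the value $V(u)$ of a position;
- the conditional expectation, given the current state, of a function of the future of a chain already constructed.

Sections 4 and 5 take such estimates as given. Section 6 implements them and accounts for their failures.

To *attach* an estimate or a coin to a chain is to draw it at each state and record it there. It is drawn with fresh randomness, from a law depending only on that state. The result is again a Markov chain, and the conditional law of the original chain's future is unchanged. We may therefore let $\mathbb E_t$ condition on attachments as well.

## 4. Reducing the width

**Lemma 7.** Take a surrogate of length $n$ and width $y$. Let $0<y'\le y$, let $\zeta,\delta>0$ and let $s\ge0$. The construction below gives a surrogate of length $n$ and width $y'$ in which every open option has size greater than $s$. The defect increases by at most $\zeta+\delta$.

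*Construction.* Attach $y'$-estimates of $V(u_t)$ and $V(o_t)$, and let $\hat U_t$ be their maximum.

If $t$ is open and $N(o_t)\le s$, also attach a $\zeta$-estimate $\hat v_t$ of $V(o_t)$, close the date, and put $g'_t=\max\{g_t,\hat U_t,\hat v_t\}$. Otherwise put $g'_t=\max\{g_t,\hat U_t\}$.

Let $d_t=g'_t-g_t$, which lies in $[0,y]$. Attach a $(\delta/n)$-estimate $f_t$ of $\mathbb E_td_{t+1}$, and put
$$r'_t=\max\{-y',\ r_t-d_t+f_t\}.$$

*Proof.* Conditions (S1) and (S3) persist. We have $U_t-y'\le g'_t\le U_t$, so $Y'_t=Y_t-d_t$ lies in $[0,y']$. Moreover,
$$r_t-d_t+f_t+\mathbb E_tY'_{t+1}\le r_t-d_t+\mathbb E_tY_{t+1}\le Y'_t,\qquad -y'+\mathbb E_tY'_{t+1}\le0\le Y'_t .$$
This proves (S2).

Next we claim that $d_t+e'_t\ge e_t-\zeta$.

- If $t$ was already closed, then $e_t=0$.
- If $t$ stays open, then $d_t+(V(o_t)-g_t-d_t)_+\ge e_t$.
- If $t$ is newly closed, then $d_t\ge(V(o_t)-\zeta-g_t)_+\ge e_t-\zeta$.

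Let $\tau$ be optimal for the old surrogate. Since $r'_t\ge r_t+\mathbb E_td_{t+1}-d_t-\delta/n$, we get
$$\mathbb E\Big[g'_0+\sum_{t<\tau}r'_t+e'_\tau\Big]\ge\mathbb E\Big[g_0+\sum_{t<\tau}r_t+d_\tau+e'_\tau\Big]-\delta\ge\mathbb E[g_0+W_0]-\zeta-\delta.\qquad\square$$

## 5. Reducing the length

This is the central step. It uses no estimates of $V$.

**Lemma 8.** Let $R\ge16$ and $k\ge28$ be integers, and let $\delta>0$. Take a surrogate of length $n=R^k$ and width $y=R^2\delta$, with at most $R$ open dates on each path. The construction below gives a surrogate of length $n/R$ and width $y$, again with at most $R$ open dates on each path. The defect increases by at most $3\delta$.

*Construction.* Put $w=R^{12}$ and $\xi=\delta/R^4$. Divide $\{0,\dots,n-1\}$ into consecutive blocks of length $w$. For $t<n$, let $b=b(t)$ be the first multiple of $w$ greater than $t$.

1. Attach a $\xi$-estimate $\hat h_t$ of
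$$h_t=\mathbb E_t\sum_{s=t}^{b-1}r_s .$$

2. Let $\nu_t$ be the first $s$ with $t<s<b$ and $\hat h_s\le\hat h_t+\xi$. If there is none, put $\nu_t=b$ and call $t$ a *record*. Attach a $\xi$-estimate $\hat L_t$ of
$$L_t=\mathbb E_t\sum_{s=t}^{\nu_t-1}r_s .$$

3. Keep date $t$ with probability $p_t$. Here $p_t=1$ if $t$ is open or $t\in\{0,n\}$. Otherwise
$$p_t=\min\{1,\ (-\hat L_t)_+/\delta\}.$$

4. Let $0=\sigma_0<\sigma_1<\cdots$ be the kept dates. For $0\le j\le n/R$, the new state at date $j$ is the old state at $\sigma_j$, with its attachments. Once $\sigma_j=n$, set all later $\sigma_i$ equal to $n$ and label the repeated states closed.

5. Attach a $(\delta/n)$-estimate of the conditional expectation of $\sum_{\sigma_j\le t<\sigma_{j+1}}r_t$ given the new state. The new reward $r'_j$ is the maximum of this estimate and $-y$.

*Proof.* The new chain is Markov and inherits (S1), (S3) and the bound on open dates. The process $Y_t+\sum_{s<t}r_s$ is a supermartingale, so optional stopping gives the last inequality in (S2). Raising a reward to $-y$ preserves that inequality because $0\le Y\le y$. It remains to bound the defect.

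**Step 1: Lemma 6 applies.** The process $W_t+\sum_{s<t}r_s$ is a supermartingale, $W\ge0$, and $\nu_t\ge t+1$. Hence
$$Q_t\ge\mathbb E_t\Big[\sum_{s=t}^{\nu_t-1}r_s+W_{\nu_t}\Big]\ge L_t\ge\hat L_t .$$
At a closed date, $a_t=(-Q_t)_+\le(-\hat L_t)_+$. Thus $a_t(1-p_t)\le\delta p_t$ for all $t<n$.

Let $\rho$ be the stopping time of Lemma 6. Let $J$ be the number of kept dates before $\rho$, so that $\sigma_J=\rho$. We will prove that
$$\mathbb EJ\le\mathbb E\sum_{t<n}1_{\{t\le\rho\}}p_t\le n/R^3.\tag{3}$$
The first inequality is clear. Date $0$ and the open dates contribute at most $R+1\le n/R^4$ to the sum. For the other dates, call $t$ *regular* if $h_t\ge-2y$, and *irregular* otherwise.

**Step 2: irregular dates.** Telescoping gives
$$h_t=W_t-\mathbb E_tW_b-\mathbb E_t\sum_{s=t}^{b-1}a_s .$$
By (2), we always have $h_t\le y$, and at an irregular date $\mathbb E_t\sum_{s=t}^{b-1}a_s>y$. The expected number of irregular dates $t\le\rho$ is therefore at most
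$$\frac1y\,\mathbb E\sum_{t<n}1_{\{t\le\rho\}}\sum_{s=t}^{b(t)-1}a_s\ \le\ \frac wy\,\mathbb E\sum_{s<\min\{n,\rho+w\}}a_s\ \le\ \frac wy(\delta+2wy).$$
The first inequality holds because each $s$ is counted for at most $w$ values of $t$. The second uses Lemma 6 and $a_s\le2y$. The final expression is at most $3w^2=3R^{24}\le3n/R^4$.

**Step 3: regular dates.** By the tower property, $h_t=L_t+\mathbb E_t[1_{\{\nu_t<b\}}h_{\nu_t}]$. On $\{\nu_t<b\}$ we have
$$h_{\nu_t}\le\hat h_{\nu_t}+\xi\le\hat h_t+2\xi\le h_t+2\xi .$$
So, at a regular date,
$$-L_t=\mathbb E_t\big[1_{\{\nu_t<b\}}(h_{\nu_t}-h_t)\big]-h_t\,\mathbb P_t(\nu_t=b)\le2\xi+2y\,\mathbb P_t(t\text{ is a record}).$$
For a closed regular date $t>0$, it follows that
$$p_t\le 3R^{-4}+2R^2\,\mathbb P_t(t\text{ is a record}).\tag{4}$$

If $t<t'$ are records in the same block, then $\hat h_{t'}>\hat h_t+\xi$. At regular dates, $\hat h_t\in[-2y-\xi,\,y]$. So on every path, each block contains at most $3y/\xi+2\le4R^6$ regular records.

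Regularity is known at date $t$. Summing (4) and taking expectations therefore bounds the contribution of these dates by
$$\frac{3n}{R^4}+2R^2\cdot\frac nw\cdot4R^6=\frac{11n}{R^4}.$$
All contributions together are at most $15n/R^4\le n/R^3$. This proves (3).

**Step 4: the defect.** Since $a_t$ is a function of the old state, $J$ is a stopping time of the new chain. Stop that chain at $J'=\min\{J,n/R\}$, and put $\theta=\sigma_{J'}\le\rho$.

By (3), $\mathbb P(\theta\ne\rho)\le R^{-2}$. Hence $\mathbb E[W_\theta-e_\theta]\le yR^{-2}=\delta$. The estimated rewards lose at most $\delta$ in total. By (1) and Lemma 6,
$$\mathbb E\Big[\sum_{j<J'}r'_j+e'_{J'}\Big]\ge\mathbb E\Big[\sum_{t<\theta}r_t+e_\theta\Big]-\delta\ge\mathbb EW_0-3\delta .$$
The initial baseline is unchanged, so the lemma follows. $\square$

## 6. Proof of Theorem 2

### The algorithm

Let $R_0\ge256$ be a power of two, to be fixed below as an absolute constant, and let $R_{i+1}=R_i^2$.

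We define a procedure $\mathrm{Value}(x,\varepsilon)$ for $\varepsilon$ an integer power of two, which loses no generality. If $x$ is a number, return it. If $\varepsilon\ge1$, return $0$. Call these cases *trivial*.

Otherwise, let $\ell\ge0$ be least with $R_\ell\ge N/\varepsilon$. Start from the initial surrogate with length $R_\ell^{27}$ and width $R_\ell\varepsilon$. Surrogates are never built in full: each is a sampling routine that calls the previous one when needed.

**Stage $i$, for $i=\ell-1,\dots,0$.** Put $R=R_i$ and $\delta=\varepsilon/R$. The current surrogate has length $R^{54}$ and width $R^2\varepsilon$.

1. Apply Lemma 7 with $y'=R\varepsilon$, $\zeta=\delta$ and $s=N/R$. The width becomes $R\varepsilon=R^2\delta$. By (S3), at most $R$ dates remain open.
2. Apply Lemma 8 for $k=54,53,\dots,28$.

The result has length $R^{27}$ and width $R\varepsilon$. The defect has increased by at most $(2+27\cdot3)\delta=83\varepsilon/R$.

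**Final stage.** Put $R=R_0$ and $\delta=\varepsilon/R_0$. The length $n=R_0^{27}$ is now a constant.

Apply Lemma 7 with $y'=R_0\varepsilon$, $\zeta=\varepsilon/4$ and $s=N$. This closes every date, so $W_n=0$ and $W_t=(r_t+\mathbb E_tW_{t+1})_+$.

Now use plain nested simulation. Put $\hat W_n=0$. Going backwards, attach $\hat W_t=(r_t+f_t)_+$, where $f_t$ is a $(\delta/n)$-estimate of $\mathbb E_t\hat W_{t+1}$. Backward induction gives
$$W_t-(n-t)\delta/n\le\hat W_t\le W_t.$$
Return a $\delta$-estimate of $\mathbb E[g_0+\hat W_0]$.

With valid estimates, the output differs from $V(x)$ by at most
$$\sum_{i\ge0}\frac{83\varepsilon}{R_i}+\frac\varepsilon4+\frac{3\varepsilon}{R_0}\le\Big(\frac{169}{R_0}+\frac14\Big)\varepsilon\le\varepsilon.\tag{5}$$

### Implementing the estimates

In a stage with parameter $R$, including the final stage, compute an $\eta$-estimate as follows.

- **For $V(u)$:** take the median of $8R^{30}+1$ independent runs of $\mathrm{Value}(u,\eta/2)$, and subtract $\eta/2$.
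- **For an expectation:** average $R^{260}$ independent samples, and subtract $\eta/2$.

Define the *difficulty* of a call to be $D=N^4/\varepsilon$. For a nontrivial call it is an integer at least $2$. The recursive calls are the following.

| Purpose | Size at most | Accuracy | Difficulty at most |
|---|---|---|---|
| $\hat U_t$ in any stage | $N$ | $R\varepsilon/2$ | $2D/R$ |
| $\hat v_t$ in stage $i$ | $N/R$ | $\varepsilon/(2R)$ | $2D/R^3$ |
| $\hat v_t$ in the final stage | $N/2$ | $\varepsilon/8$ | $D/2$ |

In particular, the recursion terminates.

A *step* of a chain draws its initial state or a successor of a given state. Stage $i$ consists of a fixed number of layers, each of which attaches estimates or skips dates. A step of one layer uses $R_i^{O(1)}$ steps of the preceding layer, because all paths in the stage have length at most $R_i^{54}$.

So there is an absolute constant $c\ge1$, **independent of $R_0$**, with the following property. One step of the output of stage $i$ uses at most $R_i^c$ operations of that stage. Here a step of the stage's input, the start of an estimate, and a recursive call each count as one operation.

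Counted in the same way, the whole final stage uses $R_0^{O(R_0^{27})}$ operations. For large $R_0$ this is at most $K=2^{R_0^{28}}$. Since $R_0R_1\cdots R_i\le R_i^2$, the total number of operations in stage $i$ during one call is at most
$$K\,(R_0R_1\cdots R_i)^c\le KR_i^{2c}.\tag{6}$$
All sample sizes are fixed in advance, so (6) holds whether or not the estimates are accurate.

Now fix $R_0$ so large that also
$$K2^{-R_0^{30}}+\sum_{i\ge0}KR_i^{2c}\,2^{-R_i^{30}}\le\frac14.\tag{7}$$

### Correctness

We show by induction on $D$ that the output is within $\varepsilon$ of $V(x)$ with probability at least $3/4$. Trivial calls are always correct.

Consider an *ideal run*, in which each computed $\eta$-estimate of a quantity $q$ is clipped to $[q-\eta,q]$ before it is used. Conditional expectations here refer to the chains defined by the preceding clipped layers. Recursive calls are ordinary runs of the algorithm. The ideal run satisfies the assumptions of Sections 3–5 exactly, so it satisfies (5).

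Conditionally on everything that happened before it starts, an estimate in the ideal run needs clipping with probability at most $2^{-R^{30}}$.

- For a median, this follows from the induction hypothesis and Hoeffding's inequality.
- For an average, the samples lie in an interval of length at most $2R^{55}\varepsilon$, and $\eta\ge\varepsilon R^{-55}$. (For the last average, note that $g_0+\hat W_0\in[V(x)-R_0\varepsilon,\,V(x)]$.) Hoeffding's inequality bounds the probability by $2\exp(-R^{40}/8)$.

By (6) and (7), with probability at least $3/4$ no estimate needs clipping. On that event, the actual run with the same randomness coincides with the ideal run. This completes the induction.

### Cost

Let $C(D)$ be the worst-case cost of a nontrivial call of difficulty at most $D$, with $C(D)=0$ for $D<2$.

Every stage $i<\ell$ has $R_i<N/\varepsilon\le D$. So by (6), the cost outside nontrivial recursive calls is at most $K'D^{2c}$, for an absolute constant $K'$. The table and (6) give
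$$C(D)\le K'D^{2c}+K\,C(D/2)+\sum_{i\ge0}KR_i^{2c}\,C(2D/R_i).$$
The constants $c,R_0,K,K'$ are already fixed. Choose $\kappa>2c$ so large that
$$K'2^{2c-\kappa}\le\frac12\qquad\text{and}\qquad K2^{-\kappa}+K\sum_{i\ge0}R_i^{2c}(2/R_i)^{\kappa}\le\frac12 .$$
This is possible because $2/R_i\le R_i^{-1/2}$. Induction now gives $C(D)\le D^\kappa=(N^4/\varepsilon)^\kappa$.

### Playing the game

A play involves fewer than $N$ decisions. At each decision, use medians to estimate both values within $\varepsilon/(4N)$, each with failure probability at most $\varepsilon/(4N)$. Choose the position with the larger estimate. The expected loss of value is at most $\varepsilon/N$ per decision, and hence at most $\varepsilon$ in total. $\square$

**Remark (bit complexity).** On estimates and rewards, the procedure only adds, subtracts, compares and scales by powers of two. A call adds $O(\log D)$ bits to the numbers returned by its subcalls, and the recursion depth is at most $\log_2D$. So for dyadic payoffs the bit complexity is also polynomial.

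## 7. Proofs of Theorem 1 and the corollaries

### Proof of Theorem 1

Theorem 2 already gives cost $(T/\varepsilon)^{O(1)}$. One more use of Lemma 6 makes the dependence on $T$ linear.

Let $k=\lceil12/\varepsilon\rceil$, and round the rewards down to multiples of $1/k$. Use the notation of Section 2 with $r=0$ and $e=Z$. Let
$$q_t=\mathbb P_t(Z_s<Z_t\text{ for all }s>t).$$
Waiting for the next reward that is at least $Z_t$ shows that $Q_t\ge Z_t(1-q_t)$. Hence $a_t\le q_t$.

At date $t$, simulate $k$ independent continuations. Abandon each one as soon as it shows a reward at least $Z_t$. Keep date $t$ if some continuation shows no such reward. Date $T$ is always kept, and for $t<T$,
$$p_t=1-(1-q_t)^k\ge kq_t(1-q_t)^k\ge k\,a_t(1-p_t).$$
So Lemma 6 applies with $\delta=1/k$.

On any path, at most $k+1$ rewards strictly exceed all later rewards. The expected number of kept dates is therefore at most $k\sum_t\mathbb Eq_t\le k(k+1)$. Put $N=k^2(k+1)$. More than $N$ dates are kept with probability at most $1/k$.

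Allow stopping only at the first $N$ kept dates. By (1), the restricted problem has value in $[\mathrm{OPT}-3/k,\ \mathrm{OPT}]$, including the rounding loss.

The restricted problem is a game of size $N$. A position is a history together with a counter $j$, which is its size. The game's simulator extends the history to the next kept date $s$. If $s=T$ or $j=1$, it returns $Z_s$. Otherwise it returns a pair: a position of size one that pays $Z_s$, and the extended history with counter $j-1$.

To bound the cost of this simulator, let $G_t$ be the time from $t$ to the next date with the same reward, or to $T$ if there is none. For each reward level these gaps are disjoint, so $\sum_tG_t\le(k+1)T$ on every path. A continuation from $t$ has expected length at most $\mathbb E_tG_t$. Hence a call to the game's simulator has expected cost $O(k^2T)$, from any position.

Apply Theorem 2 with accuracy $\varepsilon/4$, using medians to raise the success probability to $9/10$. For online play, run the test for keeping a date along the observed path. The expected total cost is $T\varepsilon^{-O(1)}$.

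Finally, abort if the cost exceeds $100/\varepsilon$ times this bound. By Markov's inequality, this lowers the success probability or the expected reward by at most $\varepsilon/100$. $\square$

### Proof of Corollary 3

Let $\mu=\mathbb EM$, which we may assume is positive. The Paley–Zygmund inequality gives $\mathbb P(M\ge\mu/2)\ge1/(4\gamma)$. Stopping at the first reward that is at least $\mu/2$ shows that $\mathrm{OPT}\ge\mu/(8\gamma)$.

By Chebyshev's inequality, $O(\gamma/\varepsilon)$ paths give an estimate $\hat\mu\in[\mu/2,3\mu/2]$ with probability at least $1-\varepsilon/100$. Truncate the rewards at $B=32\gamma^2\hat\mu/\varepsilon$. On this event, truncation loses at most
$$\mathbb E(M-B)_+\le\frac{\mathbb EM^2}{B}\le\frac{\varepsilon\mu}{16\gamma}\le\frac\varepsilon2\,\mathrm{OPT}.$$
Apply Theorem 1 to $\min\{Z_t,B\}/B$ with accuracy $\varepsilon^2/(768\gamma^3)$. Since $B\le48\gamma^2\mu/\varepsilon$, the further error is at most $\varepsilon\,\mathrm{OPT}/2$. Taking medians and halving $\varepsilon$ absorbs the failure probability. $\square$

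### Proof of Corollary 4

Let $M_t=\mathbb E_t\max_sZ_s$. This is a martingale with $M_t\ge Z_t$, and we may assume $M_0>0$.

As in [1], reweight paths by their maximum: define $\tilde{\mathbb P}$ by multiplying each one-step probability by $M_{t+1}/M_t$. A step under $\tilde{\mathbb P}$ can be simulated with $O(m)$ oracle calls. Histories with $M_t=0$ yield no reward, and we stop there. Every randomized stopping rule satisfies
$$\mathbb EZ_\tau=M_0\,\tilde{\mathbb E}[Z_\tau/M_\tau].$$
The rewards $Z_t/M_t$ lie in $[0,1]$, and $\mathrm{OPT}\ge\max_t\mathbb EZ_t\ge M_0/T$. Apply Theorem 1 under $\tilde{\mathbb P}$ with accuracy $\varepsilon/T$. Its cost bound is worst-case, so it also holds when the rule is run under $\mathbb P$. $\square$

### Proof of Corollary 5

A position is a partial transcript. Its size is $2^j$, where $j$ is the number of bits the prover has still to send. The simulator runs the verifier until the prover's next bit is due, and returns the two possible extensions. If no bit is due, it returns the verdict, $0$ or $1$.

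The root has size $2^b$, and its value is the maximum acceptance probability. Theorem 2 with $\varepsilon=1/8$ distinguishes a value of at least $2/3$ from a value of at most $1/3$. By the remark on bit complexity, this takes time $2^{O(b)}\mathrm{poly}(n)$.

With private coins, the verifier's coins are uniform among those consistent with the transcript, so the simulator first draws such coins. By [3], a probabilistic polynomial-time machine with an NP oracle can output a uniform witness of any NP relation with constant success probability, reporting failure otherwise. Repeating it $O(b+n)$ times per draw makes the total failure probability negligible. $\square$
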